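# Windowed Expanders: Cryptographic Hardness of Agnostically Learning DNF with Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

When labels come from a small DNF formula, membership queries allow learning in polynomial time under the uniform distribution [16]. In 2008, Gopalan, Kalai and Klivans [15] asked whether this remains true for arbitrary labels. Can a learner come within $\varepsilon$ of the best $s$-term DNF on $d$ variables in time $\mathrm{poly}(d,s,1/\varepsilon)$?

We show that it cannot, assuming that Goldreich's function of constant arity is one-way on expanding hypergraphs. The same assumption rules out learning depth-three circuits in polynomial time under the uniform distribution, even with queries and even to error $1/10$. Earlier hardness results at depth three under this distribution allowed only random examples.

Both results come from an unconditional construction. We build a lossless expander whose edges are indexed by a dense, CNF-definable set of strings, with each vertex of an edge read from a small window of its string. The proof of expansion resembles an argument from multi-dimensional synthetic control [1]: once several metrics are concatenated, a randomly indexed unit can almost always be rebuilt from other units.

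## 1 Introduction

Real labels seldom agree exactly with a simple rule. An *agnostic* learner therefore assumes nothing about them and competes with the best rule in a class. With membership queries under the uniform distribution, decision trees can be learned agnostically in polynomial time [14]. Whether DNF formulas can be is the main question of the COLT 2008 open problem [15].

Queries are what make a lower bound difficult. The known hard instances of small depth [6, 10] evaluate a fixed predicate on $k$ secret bits, whose addresses are listed in an $m$-bit example. A learner with queries changes one address at a time and recovers the secret. We could reveal labels only on a random set of address lists. However, security then needs that set to have density about $2^{-m/2}$ or less. The error $\varepsilon$ must be just as small, and time $\mathrm{poly}(1/\varepsilon)$ suffices to read the whole truth table. Our remedy is to let the addresses overlap.

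### 1.1 Contributions

**Hardness.** A polynomial-time agnostic query learner for DNF would invert Goldreich's function on a family of lossless expanders of constant arity. So would a polynomial-time query learner for depth-three circuits (Theorem 4.2). The learners may output arbitrary circuits.

**Construction.** For every large constant $c$, we find a set of $m$-bit strings of density $2^{-O(m/c)}$, defined by a CNF of size $2^{O(m/c)}$. Each string names a hyperedge, each vertex of which depends on only $m/c$ bits. The resulting hypergraph expands almost perfectly (Theorem 4.1).

**Analysis.** Amjad, Misra, Shah and Shen [1] observe units under several metrics and express a target unit through *donor* units. Their method rests on two points. Measurements from different metrics can be concatenated to identify the target. Also, after random re-indexing, the target has such an expression except with probability $r/N$, for $N$ units and rank $r$ [1, Proposition 4.1].

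Our proof has analogues of both points, with copying in place of linear combination. Units are strings, metrics are windows, and a donor is a unit that agrees with the target in one metric. In a minimal set that fails to expand, almost every unit can be rebuilt from earlier donors. Such sets are therefore few, and a random CNF destroys them all.

**Scope.** The reduction is unconditional, but the negative answer depends on Assumption 2.1. Some assumption is needed, since $\mathsf P=\mathsf{NP}$ would give a learner. Ours concerns all good expanders, so it is stronger than the version for random hypergraphs. Our DNF instances have $\varepsilon=s^{-2}$, and we prove nothing about constant $\varepsilon$.

### 1.2 Related Works

We discuss learning algorithms, lower bounds and local cryptography in turn.

Jackson [16] learns DNF from noiseless queries. For arbitrary labels, [14] combined with Mansour's approximation theorem [18] gives time $\mathrm{poly}(d)\,(s/\varepsilon)^{O(\log\log(s/\varepsilon)\log(1/\varepsilon))}$. Mansour's conjecture would give polynomial time for each fixed $\varepsilon$, with an exponent depending on $\varepsilon$. See [11] for the companion question of [15] about halfspaces, and [9] for recent algorithms at depth three.

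Kharitonov [17] proved hardness with queries under the uniform distribution for circuits of sufficiently large constant depth. The methods of [2, 12] make queries useless, but they work in the distribution-free model. Closest to us are Applebaum and Raykov [6] and Daniely and Vardi [10], who prove hardness at depth three from uniform random examples. Like them, we use the top OR gate to guess the input of a local predicate. By Valiant's depth reduction [22], our conclusions would also follow from an exponentially secure pseudorandom function of linear size and logarithmic depth. Linear-size candidates appear in [8], but we know no such construction from Goldreich's assumption.

That assumption originates in [13]. Long-output forms are used in [4, 6], and are supported by lower bounds against linear and algebraic attacks [5]. Limits on expander-based assumptions are known when the arity grows [7, 20]. We use only constant arity and polynomial output length. Overlapping windows go back to Nisan and Wigderson [19], and expanders built from random tables appear in Thorup [21]. Our last step, rewiring one vertex of an edge to turn prediction into inversion, is the device of Applebaum [3] and of [6].

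### 1.3 Organization

Section 2 states the problems and the assumption. Section 3 gives the construction and the inverter, and Section 4 gives their guarantees. All proofs are in Appendix A.

## 2 Problem Setup

### 2.1 Model description

A learner receives its parameters and query access to $f:\{0,1\}^d\to\{\pm1\}$, where $+1$ means true. It outputs a circuit $h$ and must succeed with probability at least $2/3$. Its error is $\mathrm{err}(h)=\Pr_x[h(x)\ne f(x)]$ for uniform $x$. Time and query bounds hold on every run.

### 2.2 Structural assumptions on the local function

Let $G$ be a hypergraph on $N$ vertices whose edges are ordered $k$-tuples of distinct vertices, and let $P:\{\pm1\}^k\to\{\pm1\}$. Goldreich's function $f_{G,P}$ maps $z\in\{\pm1\}^N$ to the list of values $P(z_{v_1},\dots,z_{v_k})$, one for each edge $(v_1,\dots,v_k)$.

**Property 2.1 ($\delta$-expansion).** Any $t\le N^{1-\delta}$ edges of $G$ cover at least $(1-\delta)kt$ vertices.

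**Property 2.2 (sensitivity).** $P(u)=u_1Q(u_2,\dots,u_k)$ for some $Q$.

The usual choice is XOR-MAJ, the product of the first $\lfloor k/2\rfloor$ inputs and the majority of the rest.

**Assumption 2.1.** There is $\delta_0\in(0,1)$ such that, for every $\tau\ge2$, there are arbitrarily large constants $k$ and sensitive $k$-ary predicates $P$ with the following property. Let $(G_N)$ be any infinite family of $\delta_0$-expanding hypergraphs of arity $k$, where $G_N$ has between $N^2$ and $N^\tau$ edges. Then no polynomial-size circuit family finds a preimage of $f_{G_N,P}(z)$, for uniform $z$, with probability at least $1/10$ for all these $N$.

This is a constant-arity form of the expander-based one-wayness assumption of [6, 13].

### 2.3 Problem statement

**Problem 1 (agnostic DNF [15]).** Given $d,s,\varepsilon$ and an arbitrary $f$, achieve $\mathrm{err}(h)\le\min_\phi\mathrm{err}(\phi)+\varepsilon$, where $\phi$ ranges over DNFs with at most $s$ terms. Polynomial time means $\mathrm{poly}(d,s,1/\varepsilon)$.

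**Problem 2 (depth three).** Given $d,s$ and an $f$ computed by an OR–AND–OR circuit with at most $s$ gates, achieve $\mathrm{err}(h)\le1/10$. Polynomial time means $\mathrm{poly}(d,s)$.

**Notation.** Logarithms are binary, $H$ is the binary entropy, and $x_S$ is the restriction of $x$ to the coordinates in $S$.

## 3 Algorithm

### 3.1 Setup

Fix an integer $c\ge16$ and $\delta\in(0,1/10]$. Choose the other parameters in the order of Table 1. The constants $c,\delta,\kappa,\ell,\sigma,k$ stay fixed, and all statements are for sufficiently large $n$.

| Parameter | Value |
|---|---|
| $\kappa$ | any number in $(0,1/(2c))$ with $H(c\kappa)\le1/c$ |
| $\ell$ | least integer with $(1-1/c)^\ell\le\kappa$ |
| $\sigma$ | $\lceil\max\{32c\ell,\ c/\kappa\}\rceil$ |
| $k$ | any integer at least $k_0=\max\{16c\ell^2/\delta,\ (\sigma+1)/\delta^2\}$ |
| $m$ | least multiple of $c^k$ that is at least $\sigma\log n$ |
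| $w$ | $m/c$ |

*Table 1: Summary of parameters. Note that $\sigma$ does not depend on $k$.*

These choices give
$$n\le2^{cw/\sigma},\qquad 2^m=O(n^\sigma).\tag{1}$$

Identify the $m$ coordinates with $[c]^k\times[m/c^k]$. For $j\in[k]$, the *window* $S_j$ consists of the coordinates $(a,i)$ with $a_j=1$. Each window has $w$ coordinates. Any $\ell$ distinct windows leave exactly $(1-1/c)^\ell m\le\kappa m$ coordinates uncovered. We call $x_{S_j}$ the $j$-th *metric* of $x$.

### 3.2 Windowed expander

**Algorithm 1.**

**Step 1. Encoding.** Take a code in $\{0,1\}^w$ with distance greater than $c\kappa w=\kappa m$ and at least $2^{w(1-1/c)}$ words. Greedy selection finds one, since a ball of radius $c\kappa w$ has at most $2^{H(c\kappa)w}$ points. Split the $m$ coordinates into $c$ blocks of length $w$. Let $\mathcal K$ be the set of strings whose blocks are all codewords. Its elements are the *units*.

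**Step 2. Thinning.** Draw $w2^w$ independent clauses. Each consists of $w$ independent uniform pairs $(i,b)\in[m]\times\{0,1\}$, and rejects $x$ when $x_i=b$ for all its pairs. Let $\mathcal C$ be the set of units that no clause rejects.

**Step 3. Hashing.** Fix disjoint $V_1,\dots,V_k\subseteq[n]$ of size $\lfloor n/k\rfloor$. Draw independent uniformly random tables $T_j:\{0,1\}^{S_j}\to V_j$, and set $g_j(x)=T_j(x_{S_j})$.

**Step 4. Labelling.** For $z\in\{\pm1\}^n$ and a sensitive predicate $P$, define
$$F_z(x)=\begin{cases}P(z_{g_1(x)},\dots,z_{g_k(x)})&x\in\mathcal C,\\-1&x\notin\mathcal C.\end{cases}$$

Step 1 ensures that $|\mathcal K|\ge2^{m-w}$ and that distinct units differ in more than $\kappa m$ coordinates. Hence concatenating metrics identifies a unit:
$$\text{two units that agree in $\ell$ metrics are equal.}\tag{2}$$

### 3.3 Inversion

A *predictor* is a randomized algorithm that knows $\mathcal C$ and makes at most $2^{m/4}$ queries to $F_z$. For every $z$, with probability at least $1/3$, it must output a randomized circuit $h$ with values in $\{\pm1\}$ such that
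$$\mathbb E[h(x)F_z(x)]\ge a:=2^{-k-2}.\tag{3}$$
The expectation is over uniform $x\in\mathcal C$ and the coins of $h$.

The next procedure builds a hypergraph $G$ on the $N=2n$ vertices $\{1,2\}\times[n]$, and attacks $y=f_{G,P}(z^1,z^2)$. For $e\in\{1,2\}$, write $\bar e=3-e$.

**Algorithm 2.**

**Step 1. Two copies.** For each $e$ and each $x\in\mathcal C$, create the edge $((e,g_1(x)),\dots,(e,g_k(x)))$, named $(e,x)$.

**Step 2. Placebo units.** Separately for each $e$, draw $M=n^5$ independent uniform pairs $(x_u,i_u)\in\mathcal C\times[n]$. Replace the first vertex of the edge $(e,x_u)$ by $(\bar e,i_u)$. If a unit is drawn more than once, use its first draw. This defines $G$.

**Step 3. Prediction.** Given $y$, run the predictor once for each $e$. Answer a query $x$ by $y_{e,x}$ if $x\in\mathcal C$, and by $-1$ otherwise. Call the output $h_e$.

**Step 4. Read-out.** Evaluate $h_e(x_u)$ with fresh coins for each $u$. For $v,i\in[n]$, compute
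$$Z_e(v,i)=\sum_{u:\ g_1(x_u)=v,\ i_u=i}h_e(x_u)\,y_{e,x_u}.$$
The $2n$ vectors $\pm(\operatorname{sign}Z_e(v,i))_{i\in[n]}$, for $v\in[n]$, are the candidates for $z^{\bar e}$. Try all $4n^2$ pairs of candidates, and return one that $f_{G,P}$ maps to $y$.

## 4 Main Results

The analysis starts from a counterpart of [1, Proposition 4.1]. In a set $A$ of units, metric $j$ of $x\in A$ is *shared* if another unit of $A$ agrees with $x$ on $S_j$. A nonempty set $A$ is a *core* if each of its units has more than $\delta k$ shared metrics.

Given an ordering of $A$, we say that $x$ has a *synthetic control* if there are $\ell$ distinct metrics, in each of which $x$ agrees with some earlier unit. By (2), these donors and metrics determine $x$. Put $D=\lceil\delta k/\ell\rceil$, so that $D\ge16c\ell$.

**Proposition 4.1.** *Every core has more than $D$ units. If a core is ordered uniformly at random, each of its units has a synthetic control with probability at least $1-\ell/(D+1)$. Consequently, for each $t\le n$, there are at most $2^{wt/8}$ cores of size $t$.*

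An arbitrary unit takes about $cw$ bits to describe, whereas a unit in a core takes at most $w/8$ bits on average. Adding metrics lowers the fraction of units without a synthetic control, and it does not enlarge the windows.

### 4.1 Expansion

**Theorem 4.1.** *Some outcome of Algorithm 1 has the following properties.*

1. *$|\mathcal C|\ge2^{m-3w-1}$, and $\mathcal C$ is the solution set of a CNF with at most $(c+w)2^w$ clauses.*
2. *Each $g_j$ depends on at most $w$ coordinates.*
3. *Every $A\subseteq\mathcal C$ with $|A|\le(2n)^{1-\delta}$ satisfies $\left|\bigcup_jg_j(A)\right|\ge(1-2\delta)k|A|$.*

From now on, fix such an outcome.

### 4.2 Hardness of Learning

**Proposition 4.2.** *Let $\alpha\ge1$ be an integer and let $c=48\alpha+16$. Suppose that a learner solves Problem 1 with at most $(ds/\varepsilon)^\alpha$ queries, or Problem 2 with at most $(ds)^\alpha$ queries. Then there is a predictor. It calls the learner once, with $d,s,1/\varepsilon\le2^{6w}$, and has overhead polynomial in $n$ and in the learner's running time.*

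**Proposition 4.3.** *Every hypergraph produced by Algorithm 2 is $3\delta$-expanding and has between $N^2$ and $N^{\sigma+1}$ edges. If a predictor runs in time $T$, then for one of these hypergraphs a circuit of size $\mathrm{poly}(n,T)$ inverts $f_{G,P}$ with probability at least $1/10$.*

**Theorem 4.2.** *Suppose that Problem 1 or Problem 2 has a polynomial-time learner. Then, for every $\delta_0\in(0,1)$, there are $\tau$ and $k_0$ such that the following holds for every $k\ge k_0$ and every sensitive $k$-ary predicate $P$. For all large even $N$, there is a $\delta_0$-expanding hypergraph $G_N$ with between $N^2$ and $N^\tau$ edges on which a polynomial-size circuit inverts $f_{G_N,P}$ with probability at least $1/10$.*

*In particular, under Assumption 2.1, neither problem has a polynomial-time learner.*

**Implications.** The hard instances have $d=s$, so even formulas with linearly many terms are hard. Moreover, $c$ is chosen from the learner's query bound alone, and $N=s^{\Omega(1)}$. Suppose, then, that Assumption 2.1 holds against circuits of size $2^{N^\beta}$ for some $\beta>0$. Propositions 4.2 and 4.3 show that any learner with polynomially many queries needs time $2^{s^{\Omega(1)}}$ on infinitely many instances.

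The labels also have a pseudorandomness property that needs no assumption.

**Proposition 4.4.** *If $P$ is XOR-MAJ and $z$ is uniform, then any $t\le(2n)^{1-\delta}$ of the labels $(F_z(x))_{x\in\mathcal C}$ are independent and uniform.*

Thus every polynomial of degree at most $(2n)^{1-\delta}$ in the truth table has the same expectation as it would for random labels on $\mathcal C$.

## 5 Conclusion

**Summary.** Under expander-based one-wayness, the main question of Gopalan, Kalai and Klivans has a negative answer, and Jackson's theorem does not extend from depth two to depth three. Overlapping windows keep the labels simple enough for a small CNF to correlate with them. The synthetic-control count shows that, on a dense set of strings, the overlaps do not harm expansion.

**Open questions.** It remains to obtain the same conclusions from random local functions, or from lattice assumptions. It also remains to determine how the exponent of $s$ must grow as $\varepsilon$ decreases.

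## References

[1] M. Amjad, V. Misra, D. Shah and D. Shen. mRSC: Multi-dimensional robust synthetic control. arXiv:1905.06400, 2019.

[2] D. Angluin and M. Kharitonov. When won't membership queries help? *JCSS*, 1995.

[3] B. Applebaum. Pseudorandom generators with long stretch and low locality from random local one-way functions. *SIAM J. Comput.*, 2013.

[4] B. Applebaum and E. Kachlon. Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error. *FOCS*, 2019.

[5] B. Applebaum and S. Lovett. Algebraic attacks against random local functions and their countermeasures. *STOC*, 2016.

[6] B. Applebaum and P. Raykov. Fast pseudorandom functions based on expander graphs. *TCC*, 2016.

[7] J. Błasiok, P. Lou, A. Rosen and M. Sudan. Expanders meet Reed–Muller: Easy instances of noisy k-XOR. Preprint, 2026.

[8] D. Boneh, Y. Ishai, A. Passelègue, A. Sahai and D. Wu. Exploring crypto dark matter. *TCC*, 2018.

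[9] X. Chen, A. Fatehpuria, S. Patel and R. Servedio. Learning depth-3 circuits with polynomial savings. arXiv:2609.18166, 2026.

[10] A. Daniely and G. Vardi. From local pseudorandom generators to hardness of learning. *COLT*, 2021.

[11] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos and N. Zarifis. Agnostically learning multi-index models with queries. arXiv:2312.16616, 2023.

[12] V. Feldman. On the power of membership queries in agnostic learning. *JMLR*, 2009.

[13] O. Goldreich. Candidate one-way functions based on expander graphs. ECCC TR00-090, 2000.

[14] P. Gopalan, A. Kalai and A. Klivans. Agnostically learning decision trees. *STOC*, 2008.

[15] P. Gopalan, A. Kalai and A. Klivans. A query algorithm for agnostically learning DNF? Open problem, *COLT*, 2008.

[16] J. Jackson. An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. *JCSS*, 1997.

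[17] M. Kharitonov. Cryptographic hardness of distribution-specific learning. *STOC*, 1993.

[18] Y. Mansour. An $O(n^{\log\log n})$ learning algorithm for DNF under the uniform distribution. *JCSS*, 1995.

[19] N. Nisan and A. Wigderson. Hardness vs randomness. *JCSS*, 1994.

[20] I. Oliveira, R. Santhanam and R. Tell. Expander-based cryptography meets natural proofs. *ITCS*, 2019.

[21] M. Thorup. Simple tabulation, fast expanders, double tabulation, and high independence. *FOCS*, 2013.

[22] L. Valiant. Graph-theoretic arguments in low-level complexity. *MFCS*, 1977.

## Appendix A. Proofs

### A.1 Proof of Proposition 4.1

**Finding donors.** Let $x$ belong to a core $A$. Choose a shared metric of $x$, and a unit of $A\setminus\{x\}$ that agrees with $x$ there. Discard all metrics in which this donor agrees with $x$. By (2), there are at most $\ell-1$ of them.

Repeat with the remaining shared metrics. After $D-1$ rounds, fewer than $\delta k$ metrics have been discarded, so a $D$-th round is possible. We obtain $D$ distinct donors, attached to $D$ distinct metrics. In particular, $|A|\ge D+1$.

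**Random re-indexing.** In a uniform ordering of $A$, the rank of $x$ among itself and its $D$ donors is uniform on $\{1,\dots,D+1\}$. If this rank exceeds $\ell$, then $x$ has a synthetic control. So $x$ lacks one with probability at most $\ell/(D+1)\le1/(16c)$.

**Counting cores.** By linearity of expectation, a core of size $t$ has an ordering in which at most $t/(16c)$ units lack a synthetic control. We describe the ordered core as follows.

- Mark the positions of the units that lack one, in at most $2^t$ ways.
- Write those units in full, in at most $2^{mt/(16c)}=2^{wt/16}$ ways.
- For every other unit, list $\ell$ pairs, each giving an earlier position and a metric. This allows at most $(tk)^{\ell t}$ choices in total.

By (2), the description determines the units one after another. For $t\le n$, equation (1) and $\sigma\ge32c\ell$ give $t^\ell\le2^{w/32}$. The number of cores of size $t$ is therefore at most
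$$\left(2k^\ell\,2^{w/16+w/32}\right)^t\le2^{wt/8}.\qquad\blacksquare$$

### A.2 Proof of Theorem 4.1

Each block constraint in Step 1 is a CNF with at most $2^w$ clauses. Together with the $w2^w$ random clauses, this gives the stated CNF size. Part 2 holds by construction.

**Thinning removes small cores.** One random clause rejects a fixed unit with probability $2^{-w}$. It rejects both of two distinct units with probability at most $2^{-w}(1-\kappa)^w$, since they differ in more than $\kappa m$ coordinates.

Let $A$ consist of $t\le n$ units. By (1) and $\sigma\ge c/\kappa$, we have $t\le2^{\kappa w}\le(1-\kappa)^{-w}$. Bonferroni's inequality shows that the clause rejects some unit of $A$ with probability at least
$$t2^{-w}-\binom t2 2^{-w}(1-\kappa)^w\ge\tfrac12\,t2^{-w}.$$
The $w2^w$ clauses are independent, so $\Pr[A\subseteq\mathcal C]\le e^{-wt/2}\le2^{-wt/2}$. By Proposition 4.1, the probability that $\mathcal C$ contains a core of size at most $n$ is at most
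$$\sum_{t>D}2^{wt/8-wt/2}\le2^{-3w},$$
where we used $D\ge16$.

**Thinning keeps many units.** The variable $X=|\mathcal C|/|\mathcal K|$ lies in $[0,1]$, and
$$\mathbb EX=(1-2^{-w})^{w2^w}\ge4^{-w}.$$
Hence $\Pr[X\ge4^{-w}/2]\ge4^{-w}/2>2^{-3w}$. We can therefore fix clauses for which $|\mathcal C|\ge2^{m-3w-1}$ and $\mathcal C$ contains no core of size at most $n$. This proves part 1.

**The metrics expand.** Put $\nu(A)=\sum_j|\{x_{S_j}:x\in A\}|$. We claim that
$$\nu(A)\ge(1-\delta)k|A|\quad\text{for all }A\subseteq\mathcal C\text{ with }|A|\le n.\tag{4}$$
Otherwise, take a violating set $A$ that is minimal under inclusion. For each $x\in A$, the number of unshared metrics of $x$ is
$$\nu(A)-\nu(A\setminus\{x\})<(1-\delta)k.$$
So $A$ is a core, which is a contradiction.

**Hashing preserves expansion.** Fix $A\subseteq\mathcal C$ of size $t$, where $1\le t\le(2n)^{1-\delta}\le n$. Reveal the $\nu(A)\le kt$ table entries used by $A$ one at a time. Given the past, each repeats an earlier value with probability at most
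$$\frac{t}{\lfloor n/k\rfloor}\le4kn^{-\delta}.$$
So the probability of at least $\delta kt$ repeats is at most $2^{kt}(4kn^{-\delta})^{\delta kt}$.

There are at most $2^{mt}$ sets of size $t$. By (1) and $\delta^2k\ge\sigma+1$,
$$\sum_{t\ge1}\left(2^{m+k}(4k)^{\delta k}n^{-\delta^2k}\right)^t=O(1/n).$$
Hence some choice of tables gives fewer than $\delta k|A|$ repeats for every such $A$. Together with (4), this proves part 3. $\blacksquare$

### A.3 Proof of Proposition 4.2

Let $\rho=|\mathcal C|/2^m$, so that $\rho\ge2^{-3w-1}$. For $b\in P^{-1}(1)$, define
$$\phi_b(x)=[x\in\mathcal C]\wedge\bigwedge_{j=1}^k[z_{g_j(x)}=b_j].$$
Each condition $[z_{g_j(x)}=b_j]$ depends on at most $w$ coordinates. So $\phi_b$ is a CNF with at most $(c+w+k)2^w\le4^w$ clauses. The solution sets of the $\phi_b$ partition $F_z^{-1}(1)$.

**Problem 1.** Set $d=s=4^w$ and $\varepsilon=2^{-4w}$. Run the learner on $f(x,\xi)=-F_z(x)$, where $\xi$ consists of $d-m$ dummy variables. It makes at most $2^{8\alpha w}\le2^{m/4}$ queries. From its output $h^*$, form $h(x)=-h^*(x,\xi)$ with $\xi$ uniform. The predictor returns either $h$ or the constant $+1$, each with probability $1/2$.

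Let $p$ be the fraction of $\mathcal C$ on which $F_z=1$. If $p>\frac12+2^{-k-2}$, the constant $+1$ satisfies (3).

Suppose instead that $p\le\frac12+2^{-k-2}$. Some $\phi_b$ accepts at least a $2^{-k}$ fraction of $F_z^{-1}(1)$, and it accepts nothing else. Its negation is a DNF with at most $s$ terms, whose error against $f$ is at most $\rho p(1-2^{-k})$. Also, $\varepsilon/\rho\le2^{1-w}\le2^{-k-3}$. When the learner succeeds, the error of $h$ conditional on $x\in\mathcal C$ is therefore at most
$$p(1-2^{-k})+\frac\varepsilon\rho\le\frac12+2^{-k-2}-2^{-k-1}+2^{-k-3}=\frac12-2^{-k-3}.$$
This gives (3). In both cases the predictor succeeds with probability at least $1/3$.

**Problem 2.** Let $L=\lfloor1/\rho\rfloor\le2^{3w+1}$ and $d=s=2^{6w}$. On $L$ disjoint $m$-bit blocks, padded with dummy variables, define
$$f(x^1,\dots,x^L,\xi)=\bigvee_{i=1}^LF_z(x^i).$$
This is an OR of at most $L2^k$ CNFs, so it has at most $1+L2^k(1+4^w)\le s$ gates. Each query to $f$ costs $L$ queries to $F_z$. The total is at most $2^{(12\alpha+4)w}=2^{m/4}$.

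Units are at distance at least $3$ from one another, so sphere packing gives $\rho\le1/(m+1)$. The event that exactly one block lies in $\mathcal C$ thus has probability
$$L\rho(1-\rho)^{L-1}\ge\frac{1-\rho}{e}\ge\frac13,$$
where $e$ here is Euler's number. On this event, $f$ equals $F_z$ at that block. A successful output $h^*$ has conditional error at most $3/10$.

Define $h(x)$ by placing $x$ in a uniform block, filling the other blocks uniformly from the complement of $\mathcal C$, drawing $\xi$ uniformly, and applying $h^*$. For uniform $x\in\mathcal C$, this reproduces the conditional distribution exactly. So the expectation in (3) is at least $2/5\ge a$, with probability at least $2/3$. $\blacksquare$

### A.4 Proof of Proposition 4.3

**The hypergraph.** Every edge has distinct vertices, because the $V_j$ are disjoint and a rewired vertex lies in the other copy. Since $c\ge16$, we have $|\mathcal C|\ge2^{3m/4}$. By (1), the number $2|\mathcal C|$ of edges lies between $N^2$ and $N^{\sigma+1}$.

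Take any $t\le N^{1-\delta}$ edges and ignore their first vertices. The remaining vertices are unchanged by the rewiring, and the two copies are disjoint. Applying Theorem 4.1 to each copy shows that the edges cover at least
$$(1-2\delta)kt-t\ge(1-3\delta)kt$$
vertices, since $k\ge1/\delta$. Thus $G$ is $3\delta$-expanding.

**An ideal run.** Fix $z=(z^1,z^2)$. Couple Step 3 with two ideal runs that use the same coins but query the true functions $F_{z^1}$ and $F_{z^2}$. The ideal runs are independent of each other and of the placebo draws. With probability at least $1/9$, both outputs satisfy (3).

We have $M=n^5\le2^{m/8}$. So the probability that a placebo unit is drawn twice in one copy, or is queried in the corresponding ideal run, is at most
$$\frac{2M^2+2M2^{m/4}}{|\mathcal C|}=o(1).$$
Outside this event, the real and ideal runs coincide. By Property 2.2, we then also have
$$y_{e,x_u}=z^{\bar e}_{i_u}\,z^e_{g_1(x_u)}\,F_{z^e}(x_u).\tag{5}$$

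**Reading the secret.** Condition on an ideal output $h_e$ that satisfies (3). Splitting (3) according to the value of $g_1(x)$, we find $v\in[n]$ with
$$\mathbb E\big[h_e(x)F_{z^e}(x)\mathbf 1\{g_1(x)=v\}\big]\ge a/n.$$
For $i\in[n]$, put
$$W_i=\sum_{u=1}^M h_e(x_u)F_{z^e}(x_u)\,\mathbf 1\{g_1(x_u)=v,\ i_u=i\}.$$
The summands are independent, lie in $[-1,1]$, and have mean at least $a/n^2$. Hoeffding's inequality gives
$$\Pr[W_i\le0]\le\exp\!\left(-\frac{Ma^2}{2n^4}\right)=\exp(-a^2n/2).$$
Since $a$ is constant, all $W_i$ are positive, for both copies, with probability $1-o(1)$.

When the runs coincide, (5) gives $Z_e(v,i)=z^e_v\,z^{\bar e}_i\,W_i$. So $z^{\bar e}$ is among the candidates for both values of $e$, and Step 4 returns a preimage. For every $z$, this happens with probability at least $1/9-o(1)\ge1/10$.

**Fixing the randomness.** Average over uniform $z$. Some choice of the placebo draws and of all other coins retains success probability at least $1/10$. Hard-wire this choice, along with $\mathcal C$ and the tables. Since $2^m=\mathrm{poly}(n)$, the resulting circuit has size $\mathrm{poly}(n,T)$. $\blacksquare$

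### A.5 Proof of Theorem 4.2

Choose an integer $\alpha\ge1$ such that the learner's time is at most $(ds/\varepsilon)^\alpha$ or $(ds)^\alpha$, as appropriate, for $d,s\ge2$. Set $c=48\alpha+16$ and $\delta=\min\{\delta_0/3,1/10\}$. Take $\sigma$ and $k_0$ from Table 1, and put $\tau=\sigma+1$.

Fix any $k\ge k_0$ and any sensitive $k$-ary predicate $P$. By Theorem 4.1 and Proposition 4.2, there is a predictor with running time $2^{O(m)}=\mathrm{poly}(n)$. Proposition 4.3 then gives the hypergraph and the inverter for every large $N=2n$. The hypergraph is $3\delta$-expanding, and hence $\delta_0$-expanding.

Finally, take $\delta_0$ from Assumption 2.1. Since $\tau$ was fixed before $k$, the assumption supplies some $k\ge k_0$ and a predicate for which no such inverter exists. This is a contradiction. $\blacksquare$

### A.6 Proof of Proposition 4.4

Let $A\subseteq\mathcal C$ be nonempty, with $|A|\le(2n)^{1-\delta}$. By Theorem 4.1, the number of vertices that occur in exactly one edge of $A$ is at least
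$$2(1-2\delta)k|A|-k|A|\ge0.6\,k|A|.$$
So some edge has at least $0.6k$ such vertices. The majority reads only $\lceil k/2\rceil<0.6k$ positions, so one of these vertices occupies an XOR position. Flipping its secret bit negates $\prod_{x\in A}F_z(x)$.

Every such product therefore has mean zero. The claimed independence follows by Fourier inversion. $\blacksquare$
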